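\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Cj}{\mathcal{C}_j}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ubd}{\overline{\dim}_B}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title{Dimension approximation of overlapping affine graph directed IFSs
by strongly separated self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
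\maketitle

\begin{abstract}
For a strongly connected graph directed system of invertible affine
contractions with arbitrary overlaps, we prove that the dimension of every
ergodic measure is attained, up to $\eps$, on a subsystem that satisfies the
strong separation condition and generates the same group of affine maps. For
similarities, and for all strongly irreducible planar systems, the dimension
of the attractor itself is approximated in this way. In particular, every
strongly irreducible planar self-affine set has equal Hausdorff and box
dimensions. An example in $\R^5$ shows that the approximation of the attractor
can fail for general affine systems.
\end{abstract}

\section{Introduction}

Our aim is to remove the overlaps from an affine graph directed system at an
arbitrarily small cost in dimension. Farkas \cite[Theorem 1.1]{Fa} did this
for similarities: the attractor contains a strongly separated self-similar set
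of almost full dimension whose orthogonal parts generate a dense subgroup of
the original group. His proof, like those of Peres and Shmerkin \cite{PS} and
of Fraser and Pollicott \cite{FP}, selects a maximal disjoint family of
cylinders of comparable size. Affine cylinders can be long and thin and can
cross each other, so such a family may be far too small.

For affine maps, Morris and Shmerkin \cite{MSh} and Morris and Sert \cite{MSe}
found subsystems of almost full affinity dimension, which are strongly
separated provided that the original system satisfies the strong open set
condition. Cao, Wang and Zhao \cite{CWZ} approximated the Lyapunov dimension
of an ergodic measure on a repeller using horseshoes. The closest work that
allows arbitrary overlaps is that of B\'ar\'any, K\"aenm\"aki and Kolossv\'ary
\cite{BKK}. Under irreducibility and pinching assumptions they use strongly
separated subsystems to recover the dimension of a self-affine set up to the
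value $1$. We approximate the Hausdorff dimension of every ergodic measure,
with no assumption on the overlaps or on the invertible linear parts. For sets
we raise the value $1$ to $2$, which settles the strongly irreducible planar
case, and we show that some assumption is necessary.

Section \ref{s:not} fixes the notation and Section \ref{s:main} states the
theorems. Consequences are drawn in Sections \ref{s:app} and \ref{s:sft}, and
the theorems are proved in Section \ref{s:proofs}.

\subsection{Definitions and notation}\label{s:not}

Let $G(\mathcal V,\E)$ be a finite strongly connected directed graph. An
\emph{affine GD-IFS} in $\R^d$ is a family of maps $S_e(x)=A_ex+v_e$,
$e\in\E$, with $A_e$ invertible and $\|A_e\|<1$. Its \emph{attractor}
$(K_1,\dots,K_q)$ consists of the nonempty compact sets with
$K_i=\bigcup S_e(K_l)$, the union being over all $l$ and all edges $e$ from
$i$ to $l$. These sets have the same dimensions. We fix a vertex $j$ and
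assume throughout that $K_j$ is not a single point. We also fix a closed ball
$B$, of radius $R$ and centred at $0$, with $S_e(B)\subseteq\inte B$ for all
$e$.

For a path $\bw=e_1\dots e_n$ put $S_\bw=S_{e_1}\circ\dots\circ S_{e_n}$ and
$A_\bw=A_{e_1}\cdots A_{e_n}$. Let $\Cj$ be the semigroup of cycles at $j$,
and let $\Gamma_j$ be the group of affine maps generated by
$\{S_\bc:\bc\in\Cj\}$. A \emph{subsystem} is a nonempty finite set
$W\subseteq\Cj$. The IFS $\{S_\bw\}_{\bw\in W}$ has an attractor
$K_W\subseteq K_j$. We say that $W$ satisfies the \emph{strong separation
condition} (SSC) if the sets $S_\bw(K_W)$ are pairwise disjoint, and that $W$
is \emph{generating} if its maps generate $\Gamma_j$.

The GD-IFS is \emph{strongly irreducible} if, for each $1\le k<d$, the linear
parts of $\Gamma_j$ preserve no finite union of proper nonzero subspaces of
$\wedge^k\R^d$. It is \emph{pinching} if some $A_\bg$, $\bg\in\Cj$, has $d$
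eigenvalues of distinct moduli. Both properties hold when the linear parts of
$\Gamma_j$ are Zariski dense in $GL_d(\R)$.

Let $\Sigma\subseteq\E^{\mathbb Z}$ be the space of two-sided infinite paths,
with left shift $\sigma$. Write $\omega|n=\omega_0\dots\omega_{n-1}$ and
$\pi\omega=\lim_nS_{\omega|n}(0)$. If $\mu$ is an ergodic invariant
probability measure on $\Sigma$, then $\pi\mu$ is exact dimensional \cite{Fe}.
The \emph{dynamical dimension} of the GD-IFS is
\[
\dim_D=\sup_{\mu\text{ ergodic}}\dim_H\pi\mu\le\dim_HK_j .
\]
Every self-affine measure $\nu=\sum_{\bw\in W}p_\bw S_\bw\nu$ of a subsystem
satisfies
\begin{equation}\label{e:tower}
\dim_H\nu\le\dim_D .
\end{equation}
Indeed, form the tower over the Bernoulli shift $W^{\mathbb Z}$ whose height
is the length of the current cycle. Reading off the edges gives an ergodic
measure $\mu$ on $\Sigma$, and $\pi\mu$ is a finite convex combination of
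invertible affine images of $\nu$.

\subsection{The approximation theorems}\label{s:main}

The first theorem holds for every affine GD-IFS.

\begin{thm}\label{t:measure}
Let $\{S_e:e\in\E\}$ be an affine GD-IFS in $\R^d$, let $\mu$ be an ergodic
measure on $\Sigma$ and let $\eps>0$. Then there is a generating subsystem $W$
that satisfies the SSC and
\[
\dim_HK_W\ge\dim_H\pi\mu-\eps .
\]
Moreover, the equally weighted self-affine measure $\nu$ of some subset of $W$
satisfies $\nu(B(x,r))\le Cr^{\dim_H\pi\mu-\eps}$ for a constant $C$, all
$x\in\R^d$ and all $0<r<1$.
\end{thm}

The second theorem approximates the attractor itself.

\begin{thm}\label{t:set}
Let $\{S_e:e\in\E\}$ be an affine GD-IFS in $\R^d$ that satisfies one of the
following:
\begin{enumerate}
\item[(i)] the maps are similarities;
\item[(ii)] $d=2$ and the GD-IFS is strongly irreducible;
\item[(iii)] $d\ge3$, the GD-IFS is strongly irreducible and pinching, and
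$\dim_HK_j<2$.
\end{enumerate}
Then $\dim_D=\ubd K_j$, and for every $\eps>0$ there is a generating subsystem
$W$ that satisfies the SSC and
\[
\dim_HK_W>\ubd K_j-\eps\ge\dim_HK_j-\eps .
\]
\end{thm}

Case (i) contains \cite[Theorem 1.1]{Fa}, with equality of the affine groups
in place of density of the orthogonal ones. The main new cases are (ii) and
(iii). The next result shows that the hypotheses cannot simply be dropped, and
that $\dim_H\pi\mu$ cannot be replaced by $\dim_HK_j$ in Theorem
\ref{t:measure}.

\begin{thm}\label{t:example}
There is a finite IFS of invertible affine contractions of $\R^5$, with
diagonal linear parts and attractor $K$, such that
\[
\sup\{\dim_HK_W: W\text{ is a subsystem satisfying the SSC}\}<\dim_HK .
\]
\end{thm}

This is stronger than a gap between the Hausdorff and dynamical dimensions,
which Das and Simmons \cite{DS} found for systems without overlaps. We do not
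decide whether the attractor can be approximated for all the remaining planar
systems, or in case (iii) without the bound on the dimension.

\subsection{Applications of the approximation theorems}\label{s:app}

Banaji \cite{Ba} constructed a self-affine set in $\R^3$ whose box dimension
does not exist, and asked whether this can happen in the plane. For strongly
irreducible and pinching systems, equality of the Hausdorff and box dimensions
is known in the plane under exponential separation \cite{HR}, and in $\R^d$
when the upper box dimension is at most $1$ \cite{BKK}. For Zariski dense
linear parts it is known under the strong open set condition \cite{LPZ}.
Theorem \ref{t:set} immediately gives the following, with no separation
condition.

\begin{cor}
In each case of Theorem \ref{t:set} the box dimension of $K_j$ exists and
$\dim_BK_j=\dim_HK_j=\dim_D$. In particular, this holds for every strongly
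irreducible planar self-affine set.
\end{cor}

Feng \cite{Fe} proved that $\dim_H\pi\mu$ is lower semicontinuous in the
translations. Our subsystems are also stable when the linear parts vary.

\begin{cor}
For a fixed graph, $\dim_D$ is a lower semicontinuous function of
$(A_e,v_e)_{e\in\E}$. Hence $\dim_HK_j$ is lower semicontinuous, under
arbitrary affine perturbations, at every system covered by Theorem
\ref{t:set}.
\end{cor}

\begin{proof}
The proof of Theorem \ref{t:measure} gives a subsystem satisfying the
hypotheses of Lemma \ref{l:frost} with $t>\dim_D-\eps$. These hypotheses
persist under small perturbations, so by (\ref{e:tower}) all nearby systems
have dynamical dimension at least $t$. For the second statement use
$\dim_HK_j\ge\dim_D$, which is an equality at the given system.
\end{proof}

\subsection{Subshifts of finite type}\label{s:sft}

Suppose that an invertible affine contraction $S_i$ is attached to each symbol
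$i$ of an irreducible subshift of finite type. As in \cite[Section 1.4]{Fa},
take the symbols as vertices, and for each allowed transition from $i$ to $l$
draw an edge carrying the map $S_i$. The image of the subshift in $\R^d$ is
then $\bigcup_jK_j$, and its ergodic measures correspond to those on $\Sigma$.
Thus Theorems \ref{t:measure} and \ref{t:set} and their corollaries apply to
subshifts of finite type.

\section{Proofs of the theorems}\label{s:proofs}

We begin with a lemma that takes care of the group and leaves a cylinder free
for the rest of the construction.

\begin{lem}\label{l:gen}
Let $\cS\subseteq\Cj$ be a subsemigroup whose maps generate $\Gamma_j$, and
let $\bg\in\cS$. Then there are a generating subsystem $W_0\subseteq\cS$
containing a power of $\bg$, and $\bz\in\cS\setminus W_0$, such that the sets
$S_\bw(B)$, $\bw\in W_0\cup\{\bz\}$, are pairwise disjoint.
\end{lem}

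\begin{proof}
Fix paths $\ba_i$ from $j$ to $i$ and $\bb_i$ from $i$ to $j$, empty if $i=j$.
As in \cite[Lemma 2.5]{Fa}, the map of any cycle at $j$ is a product of the
maps $S_{\ba_i\bb_i}^{-1}S_{\ba_ie\bb_l}$, where $e$ is an edge from $i$ to
$l$. So $\Gamma_j$ is finitely generated, and hence is generated by the maps
of some $\bc_1,\dots,\bc_k\in\cS$.

The fixed points of the $S_\bc$, $\bc\in\Cj$, are dense in $K_j$, so
$\Gamma_j$ has no common fixed point. Thus some $\bg'\in\cS$ has a different
fixed point from $\bg$. High powers $\bx$ of $\bg$ and $\by$ of $\bg'$ satisfy
$S_\bx(B)\cap S_\by(B)=\emptyset$. Put
\[
W_0=\{\bx,\ \by\bx\}\cup\{\by\by\bx^l\by\bc_l:1\le l\le k\},
\qquad \bz=\by\by\by .
\]
As strings in the letters $\bx$ and $\by$, none of $\bx$, $\by\bx$,
$\by\by\bx^l\by$ $(0\le l\le k)$ is a prefix of another. This gives the
disjointness. The group generated by the maps of $W_0$ contains $S_\bx$, hence
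$S_\by$, hence every $S_{\bc_l}$.
\end{proof}

For an invertible linear map $T$ and a proper subspace $V$, let $\|T\|_V$ be
the norm of the induced map $\R^d/V\to\R^d/TV$.

\begin{lem}\label{l:frost}
Let $W$ be a subsystem, let $0<\lambda_1\le\dots\le\lambda_m$ and let
$g_1,\dots,g_m\in\R$. Suppose that for each $i$ there is a nonempty compact
subset $\mathcal F_i$ of a Grassmannian such that, for all
$V\in\mathcal F_i$,
\begin{enumerate}
\item[(a)] $A_\bw^{-1}V\in\inte\mathcal F_i$ for every $\bw\in W$;
\item[(b)] $\|A_\bw^{-1}\|_V<e^{\lambda_i}$ for every $\bw\in W$;
\item[(c)] each translate of $V$ meets $S_\bw(B)$ for at most $e^{-g_i}|W|$
cycles $\bw\in W$.
\end{enumerate}
Then the equally weighted self-affine measure $\nu$ of $W$ satisfies
$\nu(B(x,r))\le Cr^t$ for all $x$ and $0<r<1$, where
\[
t=\sum_{i=1}^mg_i\Big(\frac1{\lambda_i}-\frac1{\lambda_{i+1}}\Big),
\qquad\lambda_{m+1}=\infty .
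\]
Conditions (a)--(c) persist under small perturbations of the maps.
\end{lem}

\begin{proof}
Since $K_W\subseteq\inte B$, there is $\delta>0$ such that $S_\bw(B)$ contains
the $\delta$-neighbourhood of $S_\bw(K_W)$ for every $\bw\in W$. We may assume
that $r<\delta$. Put $n_i=\lfloor\log(\delta/r)/\lambda_i\rfloor$, so
$n_{m+1}=0$. Call $\bu\in W^n$ \emph{relevant} if $S_\bu(K_W)$ meets $B(x,r)$.
Prefixes of relevant words are relevant.

Let $n_{i+1}\le n<n_i$, $\bu\in W^n$ and $V\in\mathcal F_i$. By (a),
$Y=S_\bu^{-1}(x+V)$ is a translate of a member of $\mathcal F_i$. By (a) and
(b), every point of $S_\bu^{-1}B(x,r)$ is within $re^{n\lambda_i}<\delta$ of
$Y$. So if $\bu\bw$ is relevant then $Y$ meets $S_\bw(B)$, and by (c) this
happens for a proportion at most $e^{-g_i}$ of the $\bw\in W$. The proportion
of relevant words in $W^{n_1}$ is therefore at most
$\prod_ie^{-g_i(n_i-n_{i+1})}\le Cr^t$, and this proportion bounds
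$\nu(B(x,r))$.

Conditions (a) and (b) are open because $\mathcal F_i$ is compact. If (c)
failed along a sequence of systems converging to the given one, then along a
subsequence the offending subset of $W$ would be constant and the offending
affine subspaces would converge. Their limit would violate (c).
\end{proof}

Now fix an ergodic measure $\mu$. Let $0<\chi_1<\dots<\chi_m$ be the distinct
Lyapunov exponents of the cocycle $T_n(\omega)=A_{\omega|n}^{-1}$. For
$0\le i\le m$ write $\R^d=U_i(\omega)\oplus V_i(\omega)$, where $U_i$ is the
sum of the Oseledets spaces of $\chi_1,\dots,\chi_i$ and $V_i$ is the sum of
the others. The affine subspaces $Y_i(\omega)=\pi\omega+V_i(\omega)$ satisfy
\begin{equation}\label{e:equiv}
Y_i(\sigma^n\omega)=S_{\omega|n}^{-1}Y_i(\omega).
\end{equation}
Define the conditional entropies
$h_i=H_\mu(\omega_0\mid Y_i,\omega_{-1},\omega_{-2},\dots)$. Then
$h_0\ge\dots\ge h_m$, and $h_0$ is the entropy of $\mu$. Feng's
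Ledrappier--Young formula \cite[Theorem 1.3]{Fe}, which needs no separation
condition, states that, with $\chi_{m+1}=\infty$,
\begin{equation}\label{e:LY}
\dim_H\pi\mu=\sum_{i=1}^m\frac{h_{i-1}-h_i}{\chi_i}
=\sum_{i=1}^m(h_0-h_i)\Big(\frac1{\chi_i}-\frac1{\chi_{i+1}}\Big).
\end{equation}

The entropy lost in overlaps is $h_m$. We have to discard this much entropy
while almost preserving every difference $h_0-h_i$. For this we borrow the
random binning argument used for the Slepian--Wolf theorem
\cite[Section 15.4]{CT}.

On affine subspaces of a given dimension we use the metric
$\varrho(x+V,x'+V')=\|P-P'\|+\|Px-P'x'\|$, where $P$ and $P'$ are the
orthogonal projections with kernels $V$ and $V'$. For $x,x'\in B$,
\begin{equation}\label{e:metric}
\varrho(x+V,x'+V')\le(1+R)\varrho(V,V')+\|x-x'\|.
\end{equation}

\begin{lem}\label{l:colour}
Let $\eps,\theta>0$. For all large $L$ there are colourings $Z,Z_1,\dots,Z_m$
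of $\E^L$, with
\[
J=\lceil e^{Lh_m}\rceil\quad\text{and}\quad
J_i=\lceil e^{L(h_i-h_m+\eps)}\rceil
\]
colours respectively, a set $\Sigma_0$ with $\mu(\Sigma_0)>1-\theta$, and
$\delta>0$, with the following property. Let $\omega,\omega'\in\Sigma_0$ and
$1\le i\le m$. If $\varrho(Y_i(\omega),Y_i(\omega'))<\delta$ and the words
$\omega|L$ and $\omega'|L$ have the same pair of colours $(Z,Z_i)$, then
$\omega|L=\omega'|L$.
\end{lem}

\begin{proof}
Fix $i$, and let $I_k$ be the conditional information of $\omega_0$ given
$Y_i,\omega_{-1},\dots,\omega_{-k}$. By (\ref{e:equiv}), once $\omega|k$ is
known, $Y_i(\omega)$ and $Y_i(\sigma^k\omega)$ determine each other. By the
chain rule, the conditional information of $\omega|L$ given $Y_i$ is therefore
$\sum_{k<L}I_k\circ\sigma^k$. By martingale convergence for information
functions, $I_k$ converges in $L^1$ to a function with integral $h_i$. The
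ergodic theorem gives $L^{-1}\sum_{k<L}I_k\circ\sigma^k\to h_i$ in $L^1$.

Let $\Lambda_i(Y)$ be the set of words of length $L$ whose conditional
probability given $Y_i=Y$ is at least $e^{-L(h_i+\eps/2)}$. It has at most
$e^{L(h_i+\eps/2)}$ elements, and $\omega|L\in\Lambda_i(Y_i(\omega))$ with
probability tending to $1$.

Choose all colours independently and uniformly at random. For fixed $\omega$,
the probability that a word of $\Lambda_i(Y_i(\omega))$ other than $\omega|L$
gets the same pair $(Z,Z_i)$ as $\omega|L$ is at most
$e^{L(h_i+\eps/2)}/(JJ_i)\le e^{-L\eps/2}$. By Fubini's theorem, for large $L$
there are colourings and a set of measure greater than $1-\theta$ on which,
for every $i$, the word $\omega|L$ belongs to $\Lambda_i(Y_i(\omega))$ and is
the only member with its pair of colours. By Lusin's theorem this set has a
compact subset $\Sigma_0$, of measure greater than $1-\theta$, on which all
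the $Y_i$ are continuous. Two distinct words with the same pair $(Z,Z_i)$ cut
out subsets of $\Sigma_0$ whose images under $Y_i$ are compact and disjoint.
There are finitely many words, so $\delta$ exists.
\end{proof}

The first step of the next proof uses recurrence of the Oseledets splitting to
produce invariant cones, as in Katok's horseshoe construction \cite{Ka} and
the work of Feng and Shmerkin \cite{FS}. The remaining steps deal with the
overlaps.

\begin{proof}[Proof of Theorem \ref{t:measure}]
Let $0<\eps<1$. It is enough to prove the theorem with an error that tends to
$0$ with $\eps$. Take $W_0$ and $\bz$ from Lemma \ref{l:gen} with $\cS=\Cj$.

\emph{Step 1: cones.} Consider the random variable consisting of the initial
vertex of $\omega_0$ and the pairs $(U_i(\omega),V_i(\omega))$, $1\le i\le m$.
Fix a value $(p,(\bar U_i,\bar V_i)_i)$ that it takes in the support of its
distribution. Let $\ba'$ be a path from $j$ to $p$ that begins with $\bz$, and
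let $\bb$ be a path from $p$ to $j$. The condition that
$T\bar V_i\oplus\bar U_i=\R^d$ for all $i$ is Zariski open in $T\in GL_d(\R)$
and holds at the identity. The Zariski closure of the semigroup
$\{A_{\bb\ba'}^{-k}:k\ge1\}$ is a group, so the condition holds for some
$A_{\bb\ba'}^{-k}$. With $\ba=\ba'(\bb\ba')^{k-1}$ it holds for
$A_{\bb\ba}^{-1}$.

Choose compact neighbourhoods $\mathcal U_i$ of $\bar U_i$ and $\cN_i$ of
$\bar V_i$ such that each member of $\mathcal D_i=A_{\bb\ba}^{-1}\cN_i$ is
complementary to each member of $\mathcal U_i$. Choose compact neighbourhoods
$\cN_i'\subseteq\inte\cN_i$ of $\bar V_i$. Let $\Omega$ be the set of $\omega$
such that $\omega_0$ starts at $p$, and $U_i(\omega)\in\mathcal U_i$ and
$V_i(\omega)\in\cN_i'$ for all $i$. Then $\mu(\Omega)>0$. For almost every
$\omega\in\Omega$, uniformly in $V\in\mathcal D_i$,
\begin{equation}\label{e:osel}
\varrho\big(T_n(\omega)V,V_i(\sigma^n\omega)\big)\to0,
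\qquad \|T_n(\omega)\|_V\le e^{n(\chi_i+o(1))}.
\end{equation}
For the first statement, which is trivial if $i=m$, note that $V$ is the graph
of a linear map $V_i(\omega)\to U_i(\omega)$ of bounded norm. Also $T_n$
expands $V_i(\omega)$ by at least $e^{n(\chi_{i+1}-o(1))}$ and $U_i(\omega)$
by at most $e^{n(\chi_i+o(1))}$. For the second, note that each class in
$\R^d/V$ has a representative of comparable norm in $U_i(\omega)$. By Egorov's
theorem we may shrink $\Omega$, keeping $\mu(\Omega)>0$, so that
(\ref{e:osel}) is also uniform in $\omega\in\Omega$.

\emph{Step 2: choice of the words.} Apply Lemma \ref{l:colour} with
$\theta=\eps\mu(\Omega)^2/8$ and $L\ge1/\eps$. Choose $n_0$ such that for
$n\ge n_0$ the distance in (\ref{e:osel}) is less than $\delta/(4+4R)$, and
$S_\bu(B)$ has diameter less than $\delta/4$ for every path $\bu$ of length
$n$.

By the mean ergodic theorem for $\sigma^L$, there are arbitrarily large $N=ML$
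with $\mu(\Omega\cap\sigma^{-N}\Omega)\ge\mu(\Omega)^2/2$. Take such an $N$,
large. Remove from $\Omega\cap\sigma^{-N}\Omega$ the $\omega$ for which
$\sigma^{kL}\omega\notin\Sigma_0$ for more than $\eps M$ indices $0\le k<M$.
By Markov's inequality they have measure at most $\mu(\Omega)^2/8$. Remove
also those for which the cylinder of $\omega|N$ has measure greater than
$e^{-N(h_0-\eps)}$. By the Shannon--McMillan theorem the remaining set has
measure at least $\mu(\Omega)^2/4$. So its elements give at least
$e^{N(h_0-2\eps)}$ different words $\bw=\omega|N$, all of which are cycles at
$p$. For each such word fix an element $\omega^\bw$ of the remaining set with
$\omega^\bw|N=\bw$.

Cut $\bw$ into blocks of length $L$, numbered $0,\dots,M-1$. Call $k$
\emph{exceptional} if $\sigma^{kL}\omega^\bw\notin\Sigma_0$, or $kL<n_0$, or
$N-kL<n_0$. At most $2\eps M$ indices are exceptional. The \emph{label} of
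$\bw$ records the exceptional indices, the blocks at these indices, and the
colours $(Z,Z_m)$ of all the blocks. Since $M\le\eps N$, the number of labels
is at most
\[
2^M|\E|^{2\eps N}(JJ_m)^M\le|\E|^{2\eps N}e^{N(h_m+4\eps)} .
\]
So there is a set $W'$ of words with a common label such that
\begin{equation}\label{e:size}
|W'|\ge e^{N(h_0-h_m-C_1\eps)},\qquad C_1=6+2\log|\E|.
\end{equation}

\emph{Step 3: decoding.} Let $Y$ be a translate of some $V\in\mathcal D_i$.
Suppose that $\bw,\bw'\in W'$ have the same sequence of $Z_i$-colours, and
that $Y$ meets both $S_\bw(B)$ and $S_{\bw'}(B)$. We claim that $\bw=\bw'$.

If not, let $k$ be the first block in which they differ. Put $n=kL$ and write
$\bw=\bu\bv$ and $\bw'=\bu\bv'$, with $\bu$ of length $n$. Since the labels
agree, $k$ is not exceptional for either word. The affine subspace
$Y'=S_\bu^{-1}Y$ is a translate of $T_n(\omega^\bw)V$. It meets $S_\bv(B)$,
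which contains $\pi\sigma^n\omega^\bw$ and has diameter less than $\delta/4$.
By (\ref{e:metric}), $\varrho(Y',Y_i(\sigma^n\omega^\bw))<\delta/2$. The same
holds for $\bw'$. Lemma \ref{l:colour}, applied to $\sigma^n\omega^\bw$ and
$\sigma^n\omega^{\bw'}$, now shows that the $k$-th blocks agree. This
contradiction proves the claim.

Consequently the number of $\bw\in W'$ for which $Y$ meets $S_\bw(B)$ is at
most
\begin{equation}\label{e:mult}
J_i^M\le e^{N(h_i-h_m+2\eps)} .
\end{equation}
For $i=m$ the subspace $Y$ is an arbitrary point, and the $Z_m$-colours are
part of the label. So the sets $S_\bw(B)$, $\bw\in W'$, are pairwise disjoint.

\emph{Step 4: the subsystem.} Put $W_1=\{\ba\bw\bb:\bw\in W'\}$ and
$W=W_0\cup W_1$. The images of $B$ under the maps of $W_1$ are pairwise
disjoint and lie in $S_\bz(B)$. So $W$ is generating and satisfies the SSC.

We apply Lemma \ref{l:frost} to $W_1$ with $\mathcal F_i=A_\bb^{-1}\cN_i$, for
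which $A_\ba^{-1}\mathcal F_i=\mathcal D_i$. For $\bw\in W'$ we have
$V_i(\sigma^N\omega^\bw)\in\cN_i'$, so (\ref{e:osel}) gives
$A_\bw^{-1}\mathcal D_i\subseteq\inte\cN_i$ when $N$ is large. This proves
(a). As $\ba$ and $\bb$ are fixed, (\ref{e:osel}) also gives (b) with
$\lambda_i=N(\chi_i+2\eps)$. By (\ref{e:size}) and (\ref{e:mult}), (c) holds
with $g_i=N(h_0-h_i-(C_1+2)\eps)$. The resulting exponent $t$ does not depend
on $N$, and by (\ref{e:LY}) it tends to $\dim_H\pi\mu$ as $\eps\to0$.
\end{proof}

We turn to Theorem \ref{t:set}. We shall separate cylinders by position and
direction together, which allows them to cross in $\R^d$. This yields
exponential separation, and Theorem \ref{t:measure} then removes the
crossings.

Let $\alpha_1(A)\ge\dots\ge\alpha_d(A)$ be the singular values of $A$. For a
complete flag $F=(F_1\subset\dots\subset F_d)$, let $|A|_{F,k}$ be the factor
by which $A$ multiplies $k$-dimensional volume on $F_k$, with $|A|_{F,0}=1$.
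For $k-1<s\le k$ put
\[
\varphi^s(A)=\alpha_1\cdots\alpha_{k-1}\alpha_k^{s-k+1},\qquad
\varphi^s(A,F)=|A|_{F,k-1}^{k-s}\,|A|_{F,k}^{s-k+1}.
\]
Then
\begin{equation}\label{e:cocycle}
\varphi^s(A,F)\le\varphi^s(A),\qquad
\varphi^s(AA',F)=\varphi^s(A,A'F)\,\varphi^s(A',F).
\end{equation}
We use the following known result.

\begin{thm}[Hochman--Rapaport; Rapaport]\label{t:HR}
Let $\{S_\bw\}_{\bw\in W}$ be a finite IFS of invertible affine contractions
of $\R^d$, $d\ge2$, with no common fixed point. Suppose that the semigroup
generated by the linear parts acts strongly irreducibly and proximally on
$\wedge^k\R^d$ for $1\le k<d$. Suppose also that the IFS is exponentially
separated: for some $c>0$ we have $\|S_\bu-S_{\bu'}\|\ge c^n$ for all $n$ and
all distinct $\bu,\bu'\in W^n$, where affine maps are viewed as
$(d+1)\times(d+1)$ matrices. Let $\nu$ be the self-affine measure of a
positive probability vector $p$. Then $\dim_H\nu$ is at least the minimum of
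$2$ and the Lyapunov dimension. That is, $\dim_H\nu\ge s$ whenever $0<s\le2$
and
\[
H(p)+\lim_{n\to\infty}\frac1n\sum_{\bu\in W^n}p_\bu\log\varphi^s(A_\bu)\ge0 .
\]
\end{thm}

For $d=2$ this is \cite[Theorem 1.1]{HR}. For $d\ge3$, which is needed only
for case (iii), it follows from Rapaport's theorem that the projections of
$\nu$ onto planes have entropy dimension equal to this minimum
\cite[Theorem 1.12]{Ra}.

The next lemma is a variant of a theorem of Abels, Margulis and Soifer
\cite{AMS}; compare the dominated subsystems of \cite{MSe,BKK}.

\begin{lem}\label{l:align}
Let the GD-IFS be strongly irreducible and pinching, with pinching cycle
$\bg$. There are a compact set $\cN$ of flags with nonempty interior, a finite
set $Q\subseteq\Cj$ and $c>0$ such that the semigroup
$\cS=\{\bw\in\Cj:A_\bw\cN\subseteq\cN\}$ has the following properties.
\begin{enumerate}
\item[(a)] Call $\bw\in\cS$ \emph{aligned} if
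$|A_\bw|_{F,k}\ge c\|\wedge^kA_\bw\|$ for all $F\in\cN$ and all $k$. For every
$\bw\in\Cj$ there are $\bu,\bv\in Q$ such that $\bu\bw\bv$ is aligned.
\item[(b)] $\cS$ contains all high powers of $\bg$, and its maps generate
$\Gamma_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f_1,\dots,f_d$ be an eigenbasis of $A_\bg$, ordered by decreasing modulus
of the eigenvalues, and let $F^+$ be its flag. Let $\ell_k$ be the coordinate
of $f_1\wedge\dots\wedge f_k$ on $\wedge^k\R^d$. Let $\mathcal O$ be the open
set of flags $F$ such that $\ell_k$ is nonzero on $\wedge^kF_k$ for all $k$.
Then $A_\bg^nF\to F^+$ uniformly on compact subsets of $\mathcal O$. For
$M\in\operatorname{End}(\wedge^k\R^d)$ put
$D_k(M)=\ell_k(M(f_1\wedge\dots\wedge f_k))$.

The Zariski closure of $\{A_\bc:\bc\in\Cj\}$ is a group. Let $H$ be its
Zariski identity component. The $A_\bc$ that lie in $H$ are Zariski dense in
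$H$, and $H$ acts irreducibly on each $\wedge^k\R^d$ by strong irreducibility.
So, for nonzero $M_k\in\operatorname{End}(\wedge^k\R^d)$, none of the
polynomials $D_k((\wedge^kh)M_k(\wedge^kh'))$ vanishes identically on the
irreducible variety $H\times H$, and hence neither does their product. By
compactness of the set of tuples $(M_k)_k$ with $\|M_k\|=1$, there are a
finite set $Q_0\subseteq\Cj$ and $c_0>0$ such that each $\bw\in\Cj$ has
$\bu,\bv\in Q_0$ with
\[
|D_k(\wedge^kA_{\bu\bw\bv})|\ge c_0\|\wedge^kA_{\bu\bw\bv}\|
\quad\text{for all }k .
\]
Hence there are $c_1>0$ and a compact neighbourhood $\cN\subseteq\mathcal O$
of $F^+$, both independent of $\bw$, such that
\[
|\ell_k((\wedge^kA_{\bu\bw\bv})\xi)|\ge c_1\|\wedge^kA_{\bu\bw\bv}\|
\]
for $F\in\cN$ and unit vectors $\xi\in\wedge^kF_k$. This gives the volume
estimate in (a), and shows that $A_{\bu\bw\bv}\cN$ lies in a fixed compact
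subset of $\mathcal O$. Replacing $\bu$ by $\bg^n\bu$ for one large $n$ proves
(a).

All high powers of $\bg$ lie in $\cS$, so the group $\Gamma$ generated by the
maps of $\cS$ contains $S_\bg$. If $A_\bw F^+\in\mathcal O$, then
$\bg^n\bw\bg^n\in\cS$ for large $n$, so $S_\bw\in\Gamma$. For an arbitrary
$\bw\in\Cj$, the argument above, applied to the polynomials $D_k(\wedge^kh)$
and $D_k(\wedge^k(A_\bw h))$ on $H$, gives $\bv\in\Cj$ with both $A_\bv F^+$
and $A_{\bw\bv}F^+$ in $\mathcal O$. Thus
$S_\bw=S_{\bw\bv}S_\bv^{-1}\in\Gamma$.
\end{proof}

\begin{lem}\label{l:shape}
There is a constant $C$ with the following property. Let $\bw,\bw'$ be aligned
cycles such that $1/2\le\alpha_k(A_\bw)/\alpha_k(A_{\bw'})\le2$ for all $k$.
If $A_\bw\cN$ meets $A_{\bw'}\cN$, then $\|A_\bw^{-1}A_{\bw'}\|\le C$.
\end{lem}

\begin{proof}
Let $A_\bw F=A_{\bw'}F'$ with $F,F'\in\cN$. In orthonormal bases adapted to
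$F$, to $F'$ and to their common image, the two maps have upper triangular
matrices $T$ and $T'$. Write $\alpha_k=\alpha_k(T)$. By alignment
$|T_{11}\cdots T_{kk}|$ is comparable to $\alpha_1\cdots\alpha_k$, so
$|T_{kk}|$ is comparable to $\alpha_k$. For $l>k$ the product
$T_{11}\cdots T_{k-1,k-1}T_{kl}$ is a $k\times k$ minor of $T$, so
$|T_{kl}|=O(\alpha_k)$. Thus
$T=\operatorname{diag}(\alpha_1,\dots,\alpha_d)T_0$ with $T_0$ and $T_0^{-1}$
bounded. The same holds for $T'$, with a comparable diagonal factor, so
$T^{-1}T'$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:set}]
By Theorem \ref{t:measure} it suffices to show that $\dim_D\ge\ubd K_j$. Let
$N_r(X)$ be the least number of balls of radius $r$ that cover $X$. Fix a
return path to $j$ from every vertex. The positive constants $c$ and $C$ below
may change from line to line but do not depend on $r$.

Suppose first that $\Gamma_j$ consists of similarities for some inner product.
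Here we argue as in \cite[Lemma 2.6]{Fa}. Stop each infinite path from $j$
when first $\|A_\bw\|\le r$, and append the return path. For the resulting
cycles $\bc$ we have $\|A_\bc^{-1}\|<C/r$. The sets $S_\bc(B)$ have diameter
at most $Cr$, and their union comes within $Cr$ of every point of $K_j$. So a
maximal disjoint subfamily has at least $cN_r(K_j)$ members. Lemma
\ref{l:frost} with $m=1$ and $V=\{0\}$, together with (\ref{e:tower}), gives
$\dim_D\ge\log(cN_r(K_j))/\log(C/r)$. Hence $\dim_D\ge\ubd K_j$.

This proves case (i). It also proves case (ii) when the system is not
pinching. Indeed, the matrices $|\det A_\bc|^{-1/2}A_\bc$ then form an
irreducible semigroup of invertible matrices of spectral radius $1$, and such
a semigroup preserves an inner product \cite{PV}. For the remaining cases it
is enough to prove that every strongly irreducible and pinching system with
$d\ge2$ satisfies
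\begin{equation}\label{e:two}
\dim_D\ge\min\{2,\ubd K_j\},
\end{equation}
since $\ubd K_j\le2$ in case (ii) and $\dim_D<2$ in case (iii).

Let $0<s<s'<\min\{2,\ubd K_j\}$ and $k=\lceil s\rceil$. Take $\cN$, $Q$ and
$\cS$ from Lemma \ref{l:align}. Apply Lemma \ref{l:gen} to $\cS$ and a high
power of $\bg$ to get $W_0$ and $\bz$. There are arbitrarily small $r$ with
$N_r(K_j)\ge r^{-s'}$. Stop each infinite path from $j$ when first
$\alpha_k(A_\bw)\le r$. The stopped paths $\bw$ have length $O(\log(1/r))$,
they satisfy $\alpha_k(A_\bw)\ge cr$, and the sets $S_\bw(B)$ cover $K_j$.

To each stopped path assign an aligned cycle $\bc=\bu\bw\bb\bv$, where $\bb$
is the return path and $\bu,\bv\in Q$. Then
$S_\bu(S_\bw(B))\subseteq S_\bc(CB)$. Sort the stopped paths according to
$\bu$ and the dyadic sizes of the singular values of $A_\bc$. There are
$O(\log^d(1/r))$ classes. So the set $\mathcal A$ of cycles coming from one of
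the classes satisfies
\[
N_r\Big(\bigcup_{\bc\in\mathcal A}S_\bc(CB)\Big)\ge cr^{-s'}\log^{-d}(1/r).
\]
Let $W'\subseteq\mathcal A$ be maximal such that the sets
$S_\bc(B)\times A_\bc\cN$, $\bc\in W'$, are pairwise disjoint. By Lemma
\ref{l:shape}, for each $\bc'\in\mathcal A$ there is $\bc\in W'$ such that
$S_\bc^{-1}S_{\bc'}$ has bounded linear part and maps some point of $B$ into
$B$. Thus, with a larger $C$, the sets $S_\bc(CB)$, $\bc\in W'$, cover the
union above. Each of them is covered by at most
\[
C\alpha_1(A_\bc)\cdots\alpha_{k-1}(A_\bc)\,r^{1-k}\le C\varphi^s(A_\bc)r^{-s}
\]
balls of radius $r$. The numbers $\varphi^s(A_\bc)$, $\bc\in\mathcal A$, are
comparable, so
\[
|W'|\min_{\bc\in W'}\varphi^s(A_\bc)\ge cr^{s-s'}\log^{-d}(1/r).
\]
Put $W_1=\{\bz\bc:\bc\in W'\}$ and
$\psi(\bw)=\min_{F\in\cN}\varphi^s(A_\bw,F)$. By alignment
$\psi(\bz\bc)\ge c\varphi^s(A_\bc)$. So we can fix $r$ such that
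\begin{equation}\label{e:press}
|W_1|\min_{\bw\in W_1}\psi(\bw)>1 .
\end{equation}

We check the hypotheses of Theorem \ref{t:HR} for
$W=W_0\cup W_1\subseteq\cS$. As $W$ is generating, it has no common fixed
point and is strongly irreducible on all the exterior powers. It is proximal
on them because it contains a power of $\bg$. Let affine maps act on pairs
(point, flag). The maps of $W$ send $B\times\cN$ to pairwise disjoint subsets
of itself. So for distinct $\bu,\bu'\in W^n$ the map $S_\bu^{-1}S_{\bu'}$
moves $B\times\cN$ off itself. Since $B\times\cN$ has nonempty interior,
$\|S_\bu^{-1}S_{\bu'}-\mathrm{Id}\|\ge\delta$ for a fixed $\delta>0$. Thus
$\|S_\bu-S_{\bu'}\|\ge\delta/\|S_\bu^{-1}\|$, which gives exponential
separation.

By (\ref{e:cocycle}),
$\varphi^s(A_{\bw_1\dots\bw_n})\ge\psi(\bw_1)\cdots\psi(\bw_n)$ for
$\bw_1,\dots,\bw_n\in W$. So the expression in Theorem \ref{t:HR} is at least
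$H(p)+\sum_\bw p_\bw\log\psi(\bw)$. By (\ref{e:press}) this is positive when
$p$ is uniform on $W_1$, and hence also for a nearby positive probability
vector on $W$. Theorem \ref{t:HR} and (\ref{e:tower}) give $\dim_D\ge s$,
which proves (\ref{e:two}).
\end{proof}

It remains to construct the example. We use the idea of Das and Simmons
\cite{DS} that dimension can be gained by letting the frequencies of the maps
rotate periodically in logarithmic time. We add two overlapping coordinates in
which this rotation costs nothing for the full system, but is expensive for a
strongly separated subsystem.

Let $\Delta\subseteq\R^3$ be the triangle with vertices
$(2,\frac12,\frac12)$, $(\frac12,2,\frac12)$ and $(\frac12,\frac12,2)$. We
call its vertices \emph{types}, and read the indices $1,2,3$ cyclically. A
Lipschitz curve $z:[0,\infty)\to\R^3$ is \emph{admissible} if $z(0)=0$ and
$\dot z\in\Delta$ almost everywhere. For such a curve and $t>0$ define
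$\tau_i(t)\in[t/2,2t]$ by $z_i(\tau_i(t))=t$, and put
\[
P(t)=\frac1t\sum_{i=1}^3z_{i+1}(\tau_i(t)).
\]

\begin{lem}\label{l:spiral}
There is $\kappa>0$ such that for all small $\eta>0$ some admissible curve
satisfies $|z_1(\tau)-z_2(\tau)|\le2\eta\tau$ for all $\tau$, and
$P(t)\le3-\kappa\eta$ for all $t$.
\end{lem}

\begin{proof}
Let $c_i(\phi)=\cos(\phi-2\pi i/3)$ and
$z_i(\tau)=\tau\big(1+\eta c_i(\frac\kappa\eta\log\tau)\big)$. Then
$\sum_i\dot z_i=3$ and $|\dot z_i-1|\le\eta+\kappa$, so $z$ is admissible for
small $\eta$ and $\kappa$. The bound on $|z_1-z_2|$ is clear. Put
$\phi=\frac\kappa\eta\log t$ and $\phi_i=\frac\kappa\eta\log\tau_i(t)$. Then
\[
\phi_i=\phi-\frac\kappa\eta\log\big(1+\eta c_i(\phi_i)\big)
=\phi-\kappa c_i(\phi)+O(\kappa^2+\kappa\eta).
\]
Since $\sum_i(c_{i+1}-c_i)=0$ and $\sum_ic_i(c_{i+1}'-c_i')=3\sqrt3/4$
identically,
\[
P(t)=3+\eta\sum_i(c_{i+1}-c_i)(\phi_i)+O(\eta^2)
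=3-\frac{3\sqrt3}4\kappa\eta+O(\kappa^2\eta+\eta^2).
\]
As $3\sqrt3/4>1$, it suffices to take $\kappa$ small and then $\eta$ small.
\end{proof}

\begin{lem}\label{l:average}
There is an absolute constant $C_0\ge1$ such that, for every admissible curve
and all $T\ge1$,
\[
\int_1^T(P(t)-3)\frac{dt}t\ge
-C_0\int_1^T(\dot z_1-\dot z_2)^2\frac{d\tau}\tau-O(1).
\]
\end{lem}

\begin{proof}
Let $y(\tau)=z(\tau)/\tau\in\Delta$ and $\mathbf 1=(1,1,1)$. Substituting
$t=z_i(\tau)$ in the $i$-th term of $P$ turns the left hand side into
\[
\int_1^T\Theta(y)\frac{d\tau}\tau+\int_{y|_{[1,T]}}\vartheta+O(1),
\]
where
\[
\Theta(y)=\sum_i\Big(\frac{y_{i+1}}{y_i}-1\Big),\qquad
\vartheta=\sum_i\Big(\frac{y_{i+1}}{y_i}-1\Big)\frac{dy_i}{y_i}.
\]
The numbers $l_i=\log(y_{i+1}/y_i)$ are bounded and have sum $0$, so
$\Theta(y)=\sum_i(e^{l_i}-1-l_i)\ge c\|y-\mathbf 1\|^2$ on $\Delta$.

Use $x=y_1-y_2$ and $y_3$ as coordinates on $\Delta$. Integrating the
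coefficient of $dy_3$ from the side $y_3=\frac12$, we can write
$\vartheta=df+b\,dx$ with $f$ and $b$ smooth. After adding a multiple of $x$
to $f$ we have $b(\mathbf 1)=0$, so $|b(y)|\le C\|y-\mathbf 1\|$. The integral
of $df$ is bounded. With $u=\dot z_1-\dot z_2$ we have $\tau\dot x=u-x$, and
\[
\Theta(y)+b(y)(u-x)\ge-C_0(u-x)^2
\]
for a suitable $C_0$. Finally
$(u-x)^2=u^2-x^2-2\tau x\dot x\le u^2-\tau\frac{d}{d\tau}(x^2)$, and $x$ is
bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:example}]
Put $\beta=1/(6C_0)$. Fix $\eta<\kappa/(8C_0)$ as in Lemma \ref{l:spiral}, and
then $N\ge3$ such that
\begin{equation}\label{e:gap}
8C_0\beta\eta^2+9/N<\beta\kappa\eta .
\end{equation}
Index the coordinates of $\R^5$ by $I=\{1,2,3,+,-\}$. For $v\in\Delta$ define
the positive numbers
\begin{align*}
R_i(v)&=v_i,& H_i(v)&=v_i-\beta v_{i+1}\qquad(i=1,2,3),\\
R_\pm(v)&=2,& H_\pm(v)&=2+2\eta\pm(v_1-v_2).
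\end{align*}
For each type $v$ and each $i\in I$ choose a list $D_{v,i}$ of
$\lceil e^{NH_i(v)}\rceil$ \emph{digits}, all independent and uniformly
distributed in $[0,1]$. The IFS consists of the maps
\[
(x_i)_{i\in I}\longmapsto\big(e^{-NR_i(v)}x_i+a_i\big)_{i\in I},
\qquad v\text{ a type},\quad a_i\in D_{v,i}.
\]
All the ratios are less than $1/3$. By (\ref{e:gap}) it suffices to prove the
following two claims.

\emph{Claim 1. Almost surely $\dim_HK\ge5-3\beta+\beta\kappa\eta$.}

We use Falconer's transversality argument \cite{Fal}. Let $z$ be the curve of
Lemma \ref{l:spiral}, and fix a sequence of types with partial sums
$z(n)+O(1)$. To obtain one, write $z(n)$ as a combination of the three types,
with nondecreasing coefficients of sum $n$, and at each step choose the type
whose count lags furthest behind its coefficient. Let $R_i^n$ and $H_i^n$ be
the sums of $R_i$ and $H_i$ over the first $n$ types. Then
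\begin{equation}\label{e:deficit}
R_i^n-H_i^n=\beta z_{i+1}(n)+O(1)\quad(i=1,2,3),\qquad
R_\pm^n-H_\pm^n\le O(1).
\end{equation}
Choosing entries of the lists uniformly and independently along this sequence
of types defines a probability measure $\nu$ on $K$.

Let $x$ and $x'$ be two independent such points. The entries chosen for their
$i$-th coordinates agree in the first $n$ places with probability at most
$e^{-NH_i^n}$. Suppose that they first differ in place $n+1$. Then $x_i-x_i'$
is an affine function of the digit used by $x_i$ in that place, with slope of
modulus at least $e^{-NR_i^n}(1-\sum_{l\ge1}3^{-l})=\frac12e^{-NR_i^n}$. So
$|x_i-x_i'|\le e^{-Nt}$ with probability at most $4e^{-N(t-R_i^n)}$ over the
values of the digits. If $t\ge1$ and $n_i$ is the first $n$ with $R_i^n\ge t$,
it follows that
\[
\mathbb P\big(|x_i-x_i'|\le e^{-Nt}\big)
\le4\sum_{n=0}^{n_i}e^{-N(t-R_i^n+H_i^n)} .
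\]
Here the last term accounts for agreement in the first $n_i$ places. The five
coordinates are independent, so by (\ref{e:deficit}) and the monotonicity of
the $z_i$,
\[
\mathbb P\big(\|x-x'\|\le e^{-Nt}\big)\le Ct^5e^{-Nt(5-\beta P(t))}
\le Ct^5e^{-Nt(5-3\beta+\beta\kappa\eta)} .
\]
Hence the expected $s$-energy of $\nu$ is finite for every
$0<s<5-3\beta+\beta\kappa\eta$, and the claim follows.

\emph{Claim 2. For every choice of digits and every subsystem $W$ with the
SSC, $\dim_HK_W\le5-3\beta+8C_0\beta\eta^2+9/N$.}

Choose $\delta>0$ such that the images of the open $\delta$-neighbourhood $U$
of $K_W$ under the maps of $W$ are pairwise disjoint. These images lie in $U$.
Let $\bu\ne\bu'$ be words that are concatenations of members of $W$ and have
the same string of types, and so the same linear part $A$. Since they have the
same length, $S_\bu(U)\cap S_{\bu'}(U)=\emptyset$. Therefore
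$\|A^{-1}S_\bu(0)-A^{-1}S_{\bu'}(0)\|\ge\delta$, and these two points lie in
different cubes of the grid of side $\delta/3$. Suppose that the string has
length $n$ and mean $v\in\Delta$. As $\bu$ varies, the $i$-th coordinate of
$A^{-1}S_\bu(0)$ takes at most $2^ne^{NnH_i(v)}$ values, all in
$[0,2e^{NnR_i(v)}]$. So the number of such words $\bu$ is at most
\[
C_W2^{5n}\exp\Big(Nn\sum_{i\in I}\min\{H_i(v),R_i(v)\}\Big).
\]
With a larger $C_W$, still independent of $n$, the same bound holds for
subwords of concatenations, since these differ from concatenations only by a
prefix and a suffix of bounded length. Fix $L$ with $C_W\le2^L$, and put
$Q(v)=\max\{0,|v_1-v_2|-2\eta\}$. Then the number of subwords of length $L$
with a given string of types, of mean $v$, is at most
\begin{equation}\label{e:block}
2^{6L}\exp\Big(NL\big(H_1(v)+H_2(v)+H_3(v)+4-Q(v)\big)\Big).
\end{equation}

Code a point of $K_W$ by an infinite concatenation of members of $W$, and cut
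the code into blocks of length $L$. Let $z$ be the admissible curve whose
derivative on $(kL,(k+1)L)$ is the mean type of the $k$-th block. Put
\[
\Phi(t)=5-\beta P(t)-\frac1t\int_0^{t/2}Q(\dot z)\,d\tau .
\]
We have $(\dot z_1-\dot z_2)^2\le8\eta^2+3Q(\dot z)$, because $Q\le3/2$. By
Fubini's theorem,
\[
\int_1^T\frac1{t^2}\int_0^{t/2}Q(\dot z)\,d\tau\,dt
=\frac12\int_1^TQ(\dot z)\frac{d\tau}\tau+O(1).
\]
Since $3C_0\beta=1/2$, Lemma \ref{l:average} gives
\[
\int_1^T\Phi(t)\frac{dt}t\le(5-3\beta+8C_0\beta\eta^2)\log T+O(1).
\]
Let $s>5-3\beta+8C_0\beta\eta^2$. As $t\Phi(t)$ is Lipschitz, $\Phi(t)<s$ for
infinitely many integers $t$.

For an integer $t$, the value $\Phi(t)$ depends only on the first $2t+L$
types. Given these types, specify all the blocks contained in $[0,t/2]$, and,
for $i=1,2,3$, the remaining $i$-th digits up to place $\tau_i(t)$. This
locates the point within $Ce^{-Nt}$. By (\ref{e:block}), and since
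$\int_0^{\tau_i(t)}H_i(\dot z)\,d\tau=t-\beta z_{i+1}(\tau_i(t))$, there are
at most $C2^{9t}e^{Nt\Phi(t)}$ ways of doing so. Here $C$ depends on $W$, $L$
and $N$, but not on $t$ or the types. There are $3^{2t+L}$ strings of types,
and $9\cdot2^9<e^9$. So the points with $\Phi(t)<s$ are covered by
$Ce^{(Ns+9)t}$ sets of diameter at most $Ce^{-Nt}$. Every point of $K_W$ lies
in infinitely many of these covers, whence $\dim_HK_W\le s+9/N$. This proves
Claim 2 and the theorem.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AMS} H. Abels, G. A. Margulis and G. A. Soifer, Semigroups containing
proximal linear maps, \emph{Israel J. Math.} 91 (1995).
\bibitem{Ba} A. Banaji, Self-affine sets with distinct lower and upper box
dimensions, arXiv:2612.11237.
\bibitem{BKK} B. B\'ar\'any, A. K\"aenm\"aki and I. Kolossv\'ary, Projections
of self-affine sets onto lines, arXiv:2607.14740.
\bibitem{CWZ} Y. Cao, J. Wang and Y. Zhao, Dimension approximation in smooth
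dynamical systems, arXiv:2301.06233.
\bibitem{CT} T. M. Cover and J. A. Thomas, \emph{Elements of Information
Theory}, 2nd ed., Wiley, 2006.
\bibitem{DS} T. Das and D. Simmons, The Hausdorff and dynamical dimensions of
self-affine sponges: a dimension gap result, \emph{Invent. Math.} 210 (2017).
\bibitem{Fal} K. J. Falconer, The Hausdorff dimension of self-affine fractals,
\emph{Math. Proc. Cambridge Philos. Soc.} 103 (1988).
\bibitem{Fa} \'A. Farkas, Dimension approximation of attractors of graph
directed IFSs by self-similar sets, arXiv:1505.05746.
\bibitem{Fe} D.-J. Feng, Dimension of invariant measures for affine iterated
function systems, \emph{Duke Math. J.} 172 (2023); arXiv:1901.01691.
\bibitem{FS} D.-J. Feng and P. Shmerkin, Non-conformal repellers and the
continuity of pressure for matrix cocycles, \emph{Geom. Funct. Anal.} 24
(2014).
\bibitem{FP} J. M. Fraser and M. Pollicott, Micromeasure distributions and
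applications for conformally generated fractals, arXiv:1502.05609.
\bibitem{HR} M. Hochman and A. Rapaport, Hausdorff dimension of planar
self-affine sets and measures with overlaps, \emph{J. Eur. Math. Soc.} 24
(2022).
\bibitem{Ka} A. Katok, Lyapunov exponents, entropy and periodic orbits for
diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980).
\bibitem{LPZ} J. Li, W. Pan and Z. Zhang, Dimension of affine iterated
function systems on $\R^d$, arXiv:2610.15485.
\bibitem{MSe} I. D. Morris and \c{C}. Sert, A variational principle relating
self-affine measures to self-affine sets, arXiv:2303.03437.
\bibitem{MSh} I. D. Morris and P. Shmerkin, On equality of Hausdorff and
affinity dimensions, via self-affine measures on positive subsystems,
\emph{Trans. Amer. Math. Soc.} 371 (2019).
\bibitem{PS} Y. Peres and P. Shmerkin, Resonance between Cantor sets,
\emph{Ergodic Theory Dynam. Systems} 29 (2009).
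\bibitem{PV} V. Yu. Protasov and A. S. Voynov, Matrix semigroups with constant
spectral radius, \emph{Linear Algebra Appl.} 513 (2017).
\bibitem{Ra} A. Rapaport, On self-affine measures associated to strongly
irreducible and proximal systems, \emph{Adv. Math.} 449 (2024), 109734.
\end{thebibliography}
\end{document}
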